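# Polylogarithmic toughness forces a Hamilton cycle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chvátal conjectured in 1973 that every sufficiently tough graph is Hamiltonian. We prove that toughness $C\log^3 n$ forces a Hamilton cycle in every graph on $n\ge3$ vertices. The best previous bound was of order $\sqrt n$. We also prove the conjecture, with constant toughness, for every $\chi$-bounded class. This covers perfect graphs and $P_k$-free graphs, and shows that sufficiently highly connected $K_{1,r}$-free graphs are Hamiltonian.

## 1. Introduction

Let $c(G)$ be the number of components of a graph $G$. The graph is *$t$-tough* if $|S|\ge t\,c(G-S)$ whenever $c(G-S)\ge2$. Chvátal [6] conjectured that, for some constant $t_0$, every $t_0$-tough graph on at least three vertices is Hamiltonian. Bauer, Broersma and Veldman [2] showed that $t_0\ge 9/4$ is necessary.

For general $n$-vertex graphs, the best previous results are the following.

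- Toughness $(1+o(1))\sqrt{n/2}$ forces a Hamilton cycle; see Jung and Wittmann [15]. As noted in [5], this bound has stood for more than 25 years.
- Toughness $15$ forces a cycle of length $\Omega(n^{1/20})$, by Segal and Verstraete [19].
- Toughness $\omega(\log^3 n)$ forces a cycle of length $(1-o(1))n$, by Christoph, Hunter and Sudakov [5].

Our main theorem replaces $\sqrt n$ by $\log^3 n$ in the first result. It improves both the hypothesis and the conclusion of the third.

**Theorem 1.** *There is an absolute constant $C$ such that every $C(\log n)^3$-tough graph on $n\ge3$ vertices is Hamiltonian.*

The conjecture is also known for several special classes. These include chordal graphs [4, 22], claw-free graphs (see [16]) and dense almost regular graphs [20]. It is known for graphs with no induced copy of a given five-vertex linear forest other than $P_5$ (see [21]). Our second theorem gives a general criterion for constant toughness to suffice.

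**Theorem 2.** *Let $\beta\ge1$. Let $G$ be a graph on at least three vertices in which every $K_{224}$-free induced subgraph $H$ has an independent set of size at least $|H|/\beta$. If $G$ is $\max\{224,6\beta\}$-tough, then $G$ is Hamiltonian.*

A class closed under induced subgraphs is *$\chi$-bounded* if the chromatic number of its members is bounded by a function of their clique number. Below, "free" refers to induced subgraphs and $R(\cdot,\cdot)$ is the Ramsey number.

**Corollary 3.**

1. *Chvátal's conjecture holds for every $\chi$-bounded class, and in particular for $P_k$-free graphs for every $k$.*
2. *Every $1338$-tough perfect graph on at least three vertices is Hamiltonian.*
3. *For $r\ge3$, every $6(r-1)R(223,r)$-connected $K_{1,r}$-free graph is Hamiltonian.*

*Proof.* Part 1 follows directly, using Gyárfás's theorem [9] that $P_k$-free graphs are $\chi$-bounded. For part 2, take $\beta=223$.

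For part 3, a graph that is $K_{224}$-free and $K_{1,r}$-free has maximum degree less than $R(223,r)$, so we may take $\beta=R(223,r)$. A $k$-connected $K_{1,r}$-free graph $G$ is $k/(r-1)$-tough. Indeed, if $G-S$ is disconnected, each component has at least $k$ neighbours in $S$, and each vertex of $S$ has neighbours in at most $r-1$ components. ∎

Part 3 answers the qualitative form of a question of Jackson and Wormald [13]. To our knowledge, no constant connectivity was known to suffice even for $K_{1,4}$-free graphs. Kaiser and Vrána [17] settled the subclass of line graphs of rank-3 hypergraphs.

Chvátal's conjecture for arbitrary graphs, with constant toughness, remains open.

**Outline of Theorem 1.** We greedily pack small gadgets called *chains*, which can merge the cycles of a 2-factor that pass through them. Separately, we construct a sparse random set $Y$ all of whose supersets induce tough graphs. We then cover the graph by disjoint paths, each passing through a chain, so that every vertex of $Y$ is an end of a path.

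The ends therefore induce a tough graph. One matching among them connects all the chains, and Tutte's theorem matches the remaining ends. The chains merge the resulting 2-factor into a Hamilton cycle.

**Sources of ideas.** Our starting point is the method of Segal and Verstraete [19], who join cycles by disjoint paths selected through a matroid theorem. The proof of our selection lemma adapts Haxell's alternating argument [11]. Its special case without prerequisites is closely related to a theorem of Aharoni and Berger [1]. Connecting the parts of a tough graph by a matching appears in work of Hasanvand [10] and Shan [20]. Correcting parities with a second spanning tree is due to Jaeger [14]. Our switches are a form of the comparators used in [12, 7]. Section 5 uses short paths between vertices of a random dominating set, as in [3], and samples disjoint trees in the manner of Karger [18].

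## 2. Tools

Graphs are finite and simple, except for auxiliary multigraphs. We write $V=V(G)$, and $|H|$ and $e(H)$ for the numbers of vertices and edges of $H$. The set $N(X)$ consists of all vertices with a neighbour in $X$; it may meet $X$.

A non-complete $t$-tough graph has minimum degree at least $2t$. Together with the definition of toughness, this gives
$$|N(I)|\ge t|I|\qquad\text{for every independent set } I. \tag{1}$$

Besides Hall's theorem, we use three standard results.

- **Tutte's theorem** implies that every 1-tough graph of even order has a perfect matching.
- **The factor theorem** of Enomoto, Jackson, Katerinis and Saito [8]: if $k$ is a positive integer, a $k$-tough graph on $n\ge k+1$ vertices with $kn$ even has a $k$-regular spanning subgraph.
- **Chernoff's bounds:** a sum $X$ of independent indicator variables with mean $\mu$ satisfies $\Pr(X\le\mu/2)\le e^{-\mu/8}$, and $\Pr(X\ge x)\le2^{-x}$ for $x\ge6\mu$.

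**Lemma 4.** *Let $X_0,A\subseteq V$ and let $k\ge1$ be an integer. Suppose $|N(X)\cap A|\ge(k+1)|X|$ for all $X\subseteq X_0$. Then each $v\in X_0$ can be given $k$ children in $N(v)\cap A$ so that no vertex has two parents and the parent–child digraph is acyclic.*

*Proof.* By Hall's theorem, the vertices of $X_0$ can be given pairwise disjoint sets of $k+1$ children. All in-degrees are at most one, so the directed cycles are vertex-disjoint. At each $v\in X_0$ delete one outgoing arc, choosing the arc on a directed cycle if there is one. ∎

**Lemma 5.** *Let the vertices of a $t$-tough graph be partitioned into $r\ge2$ parts of size at least $t$. If a vertex set $S$ meets every edge between different parts, then $|S|\ge tr/2$.*

*Proof.* This is clear if $S$ contains at least $r/2$ whole parts. Otherwise deleting $S$ leaves more than $r/2\ge1$ components, and toughness applies. ∎

### A selection lemma

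Fix a finite matroid of rank $\rho$. The *corank* of a flat $F$ is $\rho-\operatorname{rk}F$. Suppose we are given a finite set of objects called *links*. Each link $\ell$ has

- an *element* $e(\ell)$ of the matroid;
- a set of matroid elements, called its *prerequisites*;
- a set of at most $a$ *resources*, taken from an arbitrary set.

Two links are *disjoint* if they share no resource. A link $\ell$ is *available* at a flat $F$ if its prerequisites lie in $F$ and $e(\ell)\notin F$.

**Lemma 6.** *Suppose that, for every flat $F$ of corank $\kappa\ge1$ and every set of at most $2a(\kappa-1)$ forbidden resources, some link available at $F$ uses no forbidden resource. Then there are pairwise disjoint links $\ell_1,\dots,\ell_\rho$ such that each $\ell_i$ is available at the span of $e(\ell_1),\dots,e(\ell_{i-1})$. In particular, their elements form a basis.*

*Proof.* For a set $B$ of links, the flats at which no link of $B$ is available are closed under intersection. Let $\langle B\rangle$ be the smallest such flat. It is monotone in $B$. It can be generated from any flat contained in it by repeatedly adding the element of an available link of $B$ and taking the span. Each step raises the rank by one and uses a new link, so $\operatorname{rk}\langle B\rangle\le|B|$.

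Call $B$ *good* if its links are pairwise disjoint and $\operatorname{rk}\langle B\rangle=|B|$. It suffices to find a good set of size $\rho$. Suppose there is none.

Given a good set $B$ and links $f_1,\dots,f_k$, where $k\ge0$, let $B_i$ consist of the links of $B$ disjoint from all of $f_1,\dots,f_i$. Put $F_i=\langle B_i\rangle$. Call $(B;f_1,\dots,f_k)$ a *configuration* if, for each $1\le i\le k$:

- $f_i$ is available at $F_{i-1}$;
- $f_i$ is disjoint from $f_1,\dots,f_{i-1}$ and from every link of $B\setminus B_{i-1}$.

A configuration is *open* if $B_0\supsetneq\dots\supsetneq B_k$. It is *terminal* if $k\ge1$ and $B_0\supsetneq\dots\supsetneq B_{k-1}=B_k$. Every configuration is open or has a terminal initial segment.

Every open configuration extends to a terminal one. To see this, put $b=|B\setminus B_k|\ge k$. Since $|B|<\rho$, the flat $F_k$ has corank at least $b+1$. The links $f_1,\dots,f_k$ and those of $B\setminus B_k$ use at most $2ab$ resources, so the hypothesis supplies a suitable $f_{k+1}$. Open configurations have $k\le|B|$, so repeated extension reaches a terminal one. In particular, starting from $B=\varnothing$ and $k=0$ shows that terminal configurations exist.

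Choose a terminal configuration whose *signature*
$$(\operatorname{rk}F_0,\dots,\operatorname{rk}F_{k-1},\infty)$$
is lexicographically greatest. The link $f=f_k$ is disjoint from all of $B$ and from $f_1,\dots,f_{k-1}$. Let $j\le k-1$ be least with $e(f)\notin F_j$, and put $F_i'=\langle B_i\cup\{f\}\rangle$ for $i\le j$. The prerequisites of $f$ lie in $F_{k-1}\subseteq F_j$. Hence
$$F_i'=F_i\quad(i<j),\qquad F_j'\supsetneq F_j .$$

Starting from the span of $\varnothing$, generate $F_j'$ one link at a time using $B_j\cup\{f\}$. Continue to $F'_{j-1}$ using $B_{j-1}\cup\{f\}$, and so on up to $F_0'$. The set $B'$ of links used is good.

Define $B_i'$ from $B'$ and $f_1,\dots,f_j$ as before. For $i\le j$ we have $B_i'=B'\cap(B_i\cup\{f\})$. Thus $\langle B'_i\rangle=F_i'$ and $B'\setminus B_i'\subseteq B\setminus B_i$. It follows that $(B';f_1,\dots,f_j)$ is a configuration.

If this configuration is open, it extends to a terminal one whose signature begins with $\operatorname{rk}F_0,\dots,\operatorname{rk}F_{j-1},\operatorname{rk}F_j'$. Otherwise it has a terminal initial segment with signature $(\operatorname{rk}F_0,\dots,\operatorname{rk}F_{i-1},\infty)$ for some $i\le j<k$. In either case the signature is greater than the chosen one, a contradiction. ∎

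We apply the lemma to the direct sum $M(Q,k)$ of $k$ copies of the cycle matroid of the complete graph on a set $Q$. An element of $M(Q,k)$ is a pair from $Q$ together with a *type* in $\{1,\dots,k\}$. A flat corresponds to partitions $\mathcal P_1,\dots,\mathcal P_k$ of $Q$ and has corank $\sum_j(|\mathcal P_j|-1)$. A basis consists of one spanning tree of each type.

**Lemma 7.** *Let the vertices of an 8-tough graph be partitioned into parts of size at least 8. Then the graph has a matching that becomes a spanning tree when each part is contracted.*

*Proof.* Apply Lemma 6 to $M(Q,1)$, where $Q$ is the set of parts. The links are the edges between different parts, with their two ends as resources and no prerequisites. For a partition of $Q$ into $r\ge2$ classes, at most $4(r-2)$ vertices are forbidden. By Lemma 5, some edge between different classes avoids them. ∎

## 3. Proof of Theorem 2

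We may assume that $G$ is not complete. Let $Q$ be a maximal family of disjoint cliques of size $224$, and let $W$ be the set of remaining vertices. In this section, "clique" means a member of $Q$.

By the hypothesis and (1), every $X\subseteq W$ has $|N(X)|\ge6|X|$. Use Lemma 4 to give each vertex of $W$ five children. Every walk from parents to children eventually reaches a clique, so $Q\ne\varnothing$. Partition $V$ into *groups*: the five children of a vertex form a group, and each vertex without a parent forms a group by itself.

**Step 1: selecting links.** A partition $\mathcal P$ of $Q$ defines a partial colouring of $V$. A vertex in a clique is coloured by the class of $\mathcal P$ containing that clique. Then, treating children before parents, give $w\in W$ a colour if at least three of its children have that colour. Otherwise leave $w$ uncoloured.

A link is a triple $(j,\mathcal P,P)$, where $j\in\{1,2\}$ and $P$ is a path whose ends have two different $\mathcal P$-colours. We require $P$ to be either a single edge or a path $xwy$ with $x,y$ children of $w$. The data of this link in $M(Q,2)$ are as follows.

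- Its element is a fixed pair of type $j$, with one clique from each of the two colours.
- Its prerequisites are all pairs of type $j$ inside classes of $\mathcal P$.
- Its resources are the groups meeting $P$. There are at most two.

We check the hypothesis of Lemma 6 with $a=2$. Given a flat $(\mathcal P_1,\mathcal P_2)$ of corank $\kappa\ge1$, choose $j$ so that $\mathcal P=\mathcal P_j$ has the larger number $r\ge2$ of classes. Suppose $g\le4(\kappa-1)<8r$ groups are forbidden. Their union $T$ has size at most $5g$. Assume that the path of every link $(j,\mathcal P,P)$ meets $T$.

Let $U\subseteq W$ be the set of uncoloured vertices. For all but at most $6g$ vertices $w\in U$, neither $w$ nor any of its children lies in $T$. The coloured children of such a $w$ all have the same colour, so there are at most two of them. Thus $w$ has at least three children in $U$. It follows that $|U|\ge3(|U|-6g)$, so $|U|\le9g$.

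Now colour $U$ arbitrarily. The set $T\cup U$ meets every edge between different colours and has size at most $14g<112r$. Each colour is used at least $224$ times, so this contradicts Lemma 5. Hence Lemma 6 applies.

**Step 2: extending links to the cliques.** Let $Z$ be the set of vertices on the paths of the selected links. These paths are disjoint, and each group contains at most two vertices of $Z$.

For each selected link $(j,\mathcal P,P)$, start a walk at each end of $P$. While the current vertex lies in $W$, move to a child outside $Z$ of the same $\mathcal P$-colour. Such a child exists because at least three children have that colour.

The walks start at distinct vertices of $Z$. Each later vertex lies outside $Z$ and is entered from its unique parent. The walks are therefore disjoint, and they extend the selected paths to disjoint paths with ends in cliques and interiors in $W$. Call these paths *connectors*. Each $w\in W$ has at most three children on connectors: at most two in $Z$, and at most one entered by a walk from $w$.

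The connectors of each type form a spanning tree on $Q$. Indeed, follow the order given by Lemma 6. Suppose the earlier connectors of type $j$ define the same components on $Q$ as the elements of their links. For the next link $(j,\mathcal P,P)$, the prerequisites ensure that every class of $\mathcal P$ lies in one component. Its connector therefore joins the same two components as its element.

**Step 3: covering $W$.** Form a spanning subgraph $J$ from all edges of the type-1 connectors and the odd-numbered edges of each type-2 connector. To *toggle* a type-2 connector is to use its even-numbered edges instead. This preserves the degrees of its interior vertices and changes the degree of each end between $0$ and $1$.

Process $W$ with parents before children. Join each $w$ to $2-\deg_J(w)$ of its children that lie on no connector. Afterwards, whichever connectors we toggle, every vertex of $W$ has degree two and every other vertex has degree at most one.

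Moreover, $J$ has no cycle. A cycle would contain an edge added in this process. Let $wu$ be the last such edge, with $u$ a child of $w$. Then $u\in W$ lies on no connector, so its other edge on the cycle was added later, a contradiction.

Thus the nontrivial components of $J$ are paths that cover $W$ and have their ends in cliques. Regard them as the edges of a multigraph on $Q$, allowing loops.

**Step 4: closing the cycle.** This multigraph is connected, because it contains the type-1 tree. It has an even number of vertices of odd degree. Hence some set of edges of the type-2 tree has odd degree at exactly those vertices. Toggle the corresponding connectors.

The multigraph is now connected and has all degrees even. It has an edge, since $G$ is not complete. Follow an Euler tour. At each visit to a clique, join the arriving end to the departing end inside the clique. At one visit to each clique, also pass through all of its vertices that are isolated in $J$. The result is a Hamilton cycle. ∎

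## 4. Chains

For the rest of the paper, $n=|G|$ is large and
$$L=\lceil\log_2 n\rceil,\qquad h=36L^2 .$$

The next lemma combines Mader's extremal argument for highly connected subgraphs with the density argument used to find sublinear expanders.

**Lemma 8.** *Every subgraph $J$ of $G$ with $e(J)>2hL|J|$ contains a subgraph $H$ of minimum degree greater than $2h$ such that $H-T$ has diameter at most $2L$ whenever $|T|\le h$.*

*Proof.* Put $\varepsilon=(\log_2L)/L\in(0,1)$. Then $n^\varepsilon\le L$ and $(1+\varepsilon)^L>2^{\varepsilon L}=L$. Choose $H\subseteq J$ of smallest order subject to
$$|H|\ge2h,\qquad e(H)>2h(|H|-h)^{1+\varepsilon}.$$
The graph $J$ itself satisfies these conditions. Since $\binom{2h}2<2h^2$, we have $|H|>2h$. Comparing $H$ with $H-v$ now shows that every vertex $v$ has degree greater than $2h$.

Let $u,v$ be vertices of $H-T$. Enlarge $T$ to size exactly $h$, avoiding $u$ and $v$. Let $B_i$ be the ball of radius $i$ about $u$ in $H-T$, and put $x_i=|B_i|/(|H|-h)$.

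Suppose $x_{i+1}<1$. The graphs $H[B_{i+1}\cup T]$ and $H-B_i$ have smaller order than $H$ and together contain all its edges. Each contains the closed neighbourhood of some vertex of $H$, so each has at least $2h$ vertices. Minimality gives
$$1<x_{i+1}^{1+\varepsilon}+(1-x_i)^{1+\varepsilon}\le x_{i+1}^{1+\varepsilon}+1-x_i .$$
Thus $x_{i+1}\ge x_i^{1/(1+\varepsilon)}$, and this also holds when $x_{i+1}=1$. Since $x_0\ge2^{-L}$, we get $x_L>1/2$. The same holds for $v$, so the two balls of radius $L$ meet. ∎

A *switch* is a pair $(\Sigma,\Sigma')$ of subgraphs of $G$ with the same vertex set, each consisting of two disjoint nontrivial paths. The four ends must be the same in $\Sigma$ and $\Sigma'$, but paired differently.

Suppose a 2-factor contains the two paths of $\Sigma$ on different cycles. Replacing $\Sigma$ by $\Sigma'$ then merges these two cycles into one on the same vertices. We call this *flipping* the switch.

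A *chain* consists of five disjoint cycles $C_1,\dots,C_5$ and twelve pairwise vertex-disjoint switches. For each $i\le4$, three of the switches have one path of $\Sigma$ contained in $C_i$ and the other in $C_{i+1}$.

**Lemma 9.** *Every subgraph $J$ of $G$ with $e(J)>2hL|J|$ contains a chain on at most $h$ vertices.*

*Proof.* Work in the graph $H$ from Lemma 8. As long as at most $h$ vertices have been used, two operations are possible.

First, we can join any two vertices by a path of length at most $2L$ whose interior is unused. Second, we can find an unused cycle of even length $2k\le2L$. Indeed, the unused vertices span a bipartite subgraph of minimum degree at least three. If its girth is $2k$, then $n\ge2^k$ by the Moore bound.

To build a switch, take such a cycle and write it as
$$x\,a_1\cdots a_{k-1}\,y\,b_{k-1}\cdots b_1\,x .$$
For $1\le i\le k-2$, join $a_i$ to $b_i$ by a path $P_i$ with new interior. Let $\Sigma$ consist of the paths $P_i$ and the perfect matching of the cycle containing $xa_1$. Define $\Sigma'$ using the other perfect matching.

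One path of $\Sigma$ is $x\,a_1P_1b_1\,b_2P_2a_2\cdots$. It passes through every $P_i$ and ends at one of $a_{k-1},b_{k-1}$. The second path is the edge from $y$ to the other of these two vertices. In $\Sigma'$ the roles of the letters $a$ and $b$ are exchanged. Hence $(\Sigma,\Sigma')$ is a switch.

Build twelve disjoint switches. Assign the 24 paths of their graphs $\Sigma$ to $C_1,\dots,C_5$ as the definition requires. Form each $C_i$ by joining its three or six paths cyclically with new paths.

Each switch accounts for one even cycle and $(k-2)+2\le L$ connecting paths. It therefore accounts for at most $2L+L(2L-1)\le3L^2$ vertices, and the total never exceeds $h$. ∎

## 5. Sparse sets with tough supersets

Call $Y\subseteq V$ a *frame* if
$$c(G[U])\le1+18|Y\setminus U|\qquad\text{for every }U\subseteq V .$$

**Lemma 10.** *Let $\tau$ be a positive integer. If $U$ contains $19\tau$ pairwise disjoint frames, then $G[U]$ is $\tau$-tough.*

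*Proof.* Suppose $S\subseteq U$ and $G[U\setminus S]$ has $r\ge2$ components. Each of the frames $Y$ satisfies $r\le1+18|Y\cap S|$. Hence $|Y\cap S|\ge1$, and so $r\le19|Y\cap S|$. Summing over the frames gives $|S|\ge\tau r$. ∎

Fix $m=171=19+19\cdot8$. "With high probability" means with probability tending to one as $n\to\infty$, uniformly in $G$.

**Lemma 11.** *There is an absolute constant $C_0$ with the following property. Let $G$ be non-complete and $t$-tough, where $t$ is an even integer. Let $0<p\le1/(2m)$ satisfy $pt\ge C_0L$. Then there are random pairwise disjoint sets $Y_1,\dots,Y_m$, with union $Y$, such that:*

1. *with high probability, every $Y_i$ is a frame;*
2. *for every fixed $U\subseteq V$ and every $x\ge18mp|U|$,*
$$\Pr(|Y\cap U|\ge x)\le2m\cdot2^{-x/(3m)}. \tag{2}$$

*Proof.* By the factor theorem, $G$ has a $t$-regular spanning subgraph $R$. Give each vertex a uniformly random colour in $\{1,\dots,m\}$ and mark it with probability $mp$, making all choices independently. Let $D_i$ be the set of marked vertices of colour $i$. It contains each vertex independently with probability $p$.

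Fix $i$ and write $D=D_i$. By (1), Chernoff's bound and a union bound, with high probability:

- **(D1)** $|N(I)\cap D|\ge|I|$ for every independent set $I$;
- **(D2)** every vertex has at least $pt/2$ $R$-neighbours in $D$.

For example, (D1) fails for a given $I$ with probability at most $e^{-pt|I|/8}\le n^{-3|I|}$. If (D1) or (D2) fails, put $Y_i=D$ and select no links for this colour. Otherwise proceed as follows.

**Step 1: many trees of bounded degree on $D$.** Put $k=\lfloor t/32\rfloor$. Give each vertex of $D$ sixteen *tokens* of each type $j\le k$.

A link of type $j$ is a path of length one, two or three with its ends in $D$ and its interior outside $D$, together with one type-$j$ token at each end. Its element in $M(D,k)$ is its pair of ends, with type $j$. Its resources are its two tokens and its interior vertices. It has no prerequisites.

We check the hypothesis of Lemma 6 with $a=4$. Take a flat $(\mathcal P_1,\dots,\mathcal P_k)$ of positive corank. Let the forbidden resources be a set $T\subseteq V\setminus D$ and $\tau_j$ tokens of type $j$, for each $j$. Then
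$$\sum_j\Big(\tau_j+\frac{|T|}k\Big)<8\sum_j(|\mathcal P_j|-1).$$
So for some $j$, writing $r=|\mathcal P_j|$, we have $\tau_j+|T|/k<8(r-1)$. In particular, $r\ge2$ and $|T|<tr/4$.

Let $S$ be the set of vertices of $D$ whose type-$j$ tokens are all forbidden. Then $|S|<r/2$. Let $U$ be the set of vertices outside $D$ with no neighbour in $D\setminus S$. Counting $R$-edges between $U$ and $S$ with (D2) gives $|U|\,pt/2\le t|S|$. Hence $|U|\le r/p\le tr/8$, and
$$|S\cup T\cup U|<tr/2 .$$

For each $v\notin S\cup T\cup U$, put $z(v)=v$ if $v\in D$. Otherwise let $z(v)$ be a neighbour of $v$ in $D\setminus S$. Label $v$ by the class of $\mathcal P_j$ containing $z(v)$.

At least $r-|S|>r/2\ge1$ labels occur. By toughness, some edge $uv$ of $G-(S\cup T\cup U)$ joins different labels. The path $z(u)\,u\,v\,z(v)$, with repetitions removed, gives an available link of type $j$ that uses no forbidden resource.

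Lemma 6 now supplies $k$ spanning trees on $D$, each of maximum degree at most 16. Their edges are represented by links whose interiors are pairwise disjoint, across all the trees. Fix this choice as a function of $D$ alone.

**Step 2: sampling.** *Activate* each selected link independently with probability $p$. *Keep* it if it is active and all its interior vertices have colour $i$. Let $Y_i$ consist of $D$ and the interiors of the kept links. All vertices of $Y_i$ have colour $i$, so $Y_1,\dots,Y_m$ are disjoint.

Conditional on $D$, the vertices outside $D$ have colour $i$ independently, each with probability at least $1/m-p\ge1/(2m)$. The links are therefore kept independently, each with probability at least $p'=p/(4m^2)$.

To prove (2), fix $U\subseteq V$. Let $N_i$ count the active links for colour $i$ whose interiors meet $U$. Then
$$|Y\cap U|\le\sum_i\big(|D_i\cap U|+2N_i\big).$$
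Each of the $2m$ variables $|D_i\cap U|$ and $N_i$ is stochastically dominated by $\operatorname{Bin}(|U|,p)$. If $|Y\cap U|\ge x$, one of them is at least $x/(3m)\ge6p|U|$. Chernoff's bound gives (2).

**Step 3: the frame property.** Condition on a set $D$ satisfying (D1) and (D2). Fix $S\subseteq V$ and put $s=|S|$. Let $\Gamma_j$ be the multigraph on $D\setminus S$ formed by the kept links of types at most $j$ whose paths avoid $S$. Put
$$\xi_j=\max\{0,\;c(\Gamma_j)-1-16s\}.$$

Deleting $S$, and all links meeting $S$, from the $j$th tree leaves at most $1+16s$ components. So this tree contains $\xi_{j-1}$ links that avoid $S$ and form a forest after the components of $\Gamma_{j-1}$ are contracted. Each of these links that is kept reduces the number of components by one.

Conditional on the earlier types, $\xi_j$ is therefore dominated by $\operatorname{Bin}(\xi_{j-1},1-p')$. By induction, $\xi_k$ is dominated by $\operatorname{Bin}(n,(1-p')^k)$. For large $C_0$ this gives
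$$\Pr(\xi_k\ge s+1)\le\big(ne^{-p'k}\big)^{s+1}\le n^{-3(s+1)} .$$
By a union bound, with high probability $c(\Gamma_k)\le1+17|S|$ for every $S\subseteq V$.

Assume this holds. Take any $U\subseteq V$ and put $S=Y_i\setminus U$. Kept links avoiding $S$ lie in $G[U]$, so at most $1+17|S|$ components of $G[U]$ meet $D$.

Choose one vertex from each remaining component. These vertices form an independent set $I$ with $N(I)\cap D\subseteq S$. By (D1), $|I|\le|S|$. Thus $c(G[U])\le1+18|S|$, and $Y_i$ is a frame. ∎

## 6. Proof of Theorem 1

Let $C_1$ be a sufficiently large absolute integer constant, and put
$$t=C_1hL=36C_1L^3,\qquad p=\frac1{288mh}.$$
Then $t$ is even and $pt\ge C_0L$. We show that a non-complete $t$-tough graph $G$ is Hamiltonian when $n$ is large. This suffices, because enlarging $C$ makes the hypothesis of Theorem 1 force completeness for the remaining values of $n$.

Fix a $t$-regular spanning subgraph $R$. Take a maximal family of disjoint chains, each on at most $h$ vertices, and let $W$ be the set of remaining vertices. By Lemma 9, every subgraph of $G[W]$ has average degree at most $4hL$. We can therefore order $W$ so that each vertex has at most $4hL$ later neighbours in $W$.

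Partition $V$ into *blocks*: the vertex sets of the chains, and the singletons of $W$.

### Step 1: random attachment points

Take $Y_1,\dots,Y_m$ and $Y$ from Lemma 11. Independently, form a set $A_0$ by choosing at most one vertex from each block. Make these choices independently for different blocks, with each vertex chosen with probability exactly $1/h$.

Call a block *intact* if it is disjoint from $Y$. Let $A$ consist of the vertices of $A_0$ in intact blocks.

For every fixed $U\subseteq V$, we claim that
$$\Pr\Big(|U\cap A|<\frac{|U|}{4h}\Big)\le e^{-|U|/(8h)}+2m\cdot2^{-|U|/(12mh)}. \tag{3}$$
The first term bounds the probability that $b=|U\cap A_0|$ is less than $|U|/(2h)$. Condition on a choice of $A_0$ with $b\ge|U|/(2h)$. The $b$ blocks meeting $U\cap A_0$ contain at most $hb$ vertices, and $b/2\ge18mphb$. By (2), the probability that $Y$ meets at least half of these blocks is at most $2m\cdot 2^{-b/(6m)}$. This proves (3).

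With high probability, all the $Y_i$ are frames and the following statements hold.

- **(a)** Every independent set $I$ has $|N(I)\cap A|\ge C_1L|I|/4$.
- **(b)** Every vertex has at least $t/(4h)$ $R$-neighbours in $A$, and at most $t/(16h)$ $R$-neighbours in $Y$.
- **(c)** The graph $G[W\cap A]$ is $24L$-colourable.

For (a), apply (3) to $N(I)$. By (1), the failure probability is at most $n^{-3|I|}$, which allows a union bound. For (b), apply (3) and (2) to each $R$-neighbourhood, noting that $18mpt=t/(16h)$.

For (c), each vertex of $W$ has, in expectation, at most $4L$ later neighbours in $W\cap A_0$. By Chernoff's bound, with high probability every vertex of $W$ has fewer than $24L$. Greedy colouring then gives (c).

Fix an outcome with all these properties.

### Step 2: a spanning system of paths

Consider the vertices that lie neither in an intact chain nor in $Y\cup A$. Partition them into as few paths as possible, allowing single vertices. Choose one end of each path, and let $I_0$ be the set of chosen ends. By minimality, $I_0$ is independent. Put
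$$X_0=Y\cup(W\cap A)\cup I_0 .$$

We claim that $|N(X)\cap A|\ge2|X|$ for every $X\subseteq X_0$. If at least half of $X$ lies in $Y$, counting $R$-edges with (b) gives
$$|N(X)\cap A|\ge4|X\cap Y|\ge2|X|.$$
Otherwise, at least half of $X$ lies in $(W\cap A)\cup I_0$. By (c), this set induces a $25L$-colourable graph, so $X$ contains an independent set of size at least $|X|/(50L)$. Then (a) gives $|N(X)\cap A|\ge C_1|X|/200\ge2|X|$, proving the claim.

Lemma 4 with $k=1$ gives an injection $\varphi:X_0\to A$ such that each $v\varphi(v)$ is an edge of $G$ and the arcs $v\to\varphi(v)$ form disjoint directed paths. Each of these paths has its interior in $W\cap A$ and ends at the vertex of $A$ in some intact chain. Vertices of $Y\cup I_0$ occur only as first vertices.

Delete one edge from each cycle of each intact chain. If the cycle contains a vertex of $A$, delete an edge at that vertex. Call the resulting paths *stems*. Let $J$ be the union of

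- all the stems;
- the paths used to define $I_0$;
- the edges $v\varphi(v)$ for $v\in X_0$.

Then $J$ is a spanning subgraph of $G$ whose components are paths, each containing exactly one stem. In each intact chain, at most one stem has been extended, and only at one end.

Let $Z$ be the set of ends of the paths of $J$. Then $|Z|$ is even and $Y\subseteq Z$. An intact chain *owns* the ten ends of the five paths containing its stems. At least nine of these ends lie in the chain itself, and hence outside $Y$.

### Step 3: matching the ends

Put $Y'=Y_1\cup\dots\cup Y_{19}$. The set $Z\setminus Y'$ contains the other $152$ frames, so it induces an 8-tough graph by Lemma 10. Ownership partitions this set into parts of size at least nine, one for each intact chain. By Lemma 7, there is a matching $M$ in $G[Z\setminus Y']$ that forms a spanning tree on these parts.

The set $Z\setminus V(M)$ has even size and contains the nineteen frames of $Y'$. By Lemma 10 and Tutte's theorem, it spans a perfect matching $M'$.

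Every path of $J$ has at least three vertices, so no edge of $J$ has both ends in $Z$. Hence $J\cup M\cup M'$ is a 2-factor of $G$.

### Step 4: merging the cycles

In an intact chain, consider the three disjoint switches between $C_i$ and $C_{i+1}$. Only two edges were deleted from these two cycles. So at least one of the three switches still has its graph $\Sigma$ contained in $J$. Choose one such switch for every intact chain and every $i\le4$.

Go through the chosen switches one at a time. Flip a switch if its two paths lie on different cycles of the current 2-factor. The switches are vertex-disjoint, so a flip does not affect the others. Each flip merges two cycles, so vertices on a common cycle remain on a common cycle.

At the end, the vertices of the five stems of any intact chain lie on one cycle. This cycle also contains all ends owned by the chain. Since $M$ connects the intact chains, it is the same cycle for all of them. Every path of $J$ contains a stem and $J$ is spanning, so this cycle contains every vertex of $G$. ∎
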